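# Centralizers, surface subgroups, and three-manifolds without conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ivanov and Kapovitch proved that centralizers virtually split in the fundamental group of a closed manifold without conjugate points. We strengthen this to an obstruction that couples different centralizers, and prove a converse in dimension three. Apart from one explicit borderline family, a closed aspherical 3-manifold carries a metric without conjugate points if and only if it is flat or its fundamental group contains a closed hyperbolic surface group.

## 1. Introduction

All manifolds are connected, and all metrics are Riemannian and $C^\infty$.

### Known results

Let $\Gamma$ be the fundamental group of a closed manifold without conjugate points. Its abelian subgroups are finitely generated and undistorted, and its solvable subgroups are virtually abelian (Croke–Schroeder [CS], Lebedeva [Leb], Dibble [D]). The main theorem of Ivanov and Kapovitch [IK] says that the centralizer $Z(\gamma)$ of each $\gamma\ne1$ virtually splits over $\gamma$. Equivalently, $[\gamma]\neq0$ in $H_1(Z(\gamma);\mathbb R)$.

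The closed 3-manifolds that carry nonpositively curved metrics are known, by geometrization and work of Leeb and Buyalo–Kobel'skii; see [L, BS]. Ivanov and Kapovitch asked which graph manifolds carry metrics without conjugate points, and proposed a two-piece test family [IK, Question 8.2]. In September 2026, OpenAI [O] constructed such a metric on one graph manifold that has no nonpositively curved metric.

### New results

Write $|\gamma|$ for the minimal length of a closed curve in the free homotopy class of $\gamma$.

**Theorem A.** *Let $\Gamma$ be the fundamental group of a closed manifold without conjugate points, of any dimension.*

*(a) For $\gamma\ne1$, the formula*
$$\ell_\gamma(\eta)=\lim_{m\to+\infty}\big(|\gamma^m\eta|-m|\gamma|\big)$$
*defines a homomorphism $Z(\gamma)\to\mathbb R$ with $\ell_\gamma(\gamma)=|\gamma|$ and $|\ell_\gamma(\eta)|\le|\eta|$. On every subgroup of $Z(\gamma)$ containing $\gamma$, it is the only homomorphism with these two properties.*

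*(b) If $1\ne\eta\in Z(\gamma)$ and $\ell_\gamma(\eta)=\pm|\eta|$, then $\ell_\eta(\gamma)=\pm|\gamma|$, with the same sign.*

*(c) Let $\gamma_1,\dots,\gamma_k\ne1$. Suppose that for each $i$ there is a finite, possibly empty, sum*
$$[\gamma_i]=\sum_s c_{is}[\eta_{is}]\quad\text{in }H_1(Z(\gamma_i);\mathbb R),$$
*where $\eta_{is}\in Z(\gamma_i)$ is conjugate in $\Gamma$ to $\gamma_{j(i,s)}^{\pm1}$. Then the matrix $B_{ij}=\sum_{s:\,j(i,s)=j}|c_{is}|$ has spectral radius at least $1$.*

The theorem of Ivanov and Kapovitch is the case $k=1$, $B=0$ of (c). Part (c) is strictly stronger in every dimension $n\ge3$ (§6.3).

Our main result is that this obstruction is sharp in dimension three, up to a borderline case. A *graph manifold* will mean a closed aspherical non-geometric 3-manifold whose geometric decomposition has only $\mathbb H^2\times\mathbb R$ pieces. The splitting surfaces are tori or Klein bottles, possibly one-sided. Call it *good* if it is oriented, the splitting surfaces are tori, the pieces have orientable bases, and no piece is adjacent to itself. Every graph manifold has a good finite cover [N, §2].

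Let $N_i$ be the pieces of a good graph manifold, with oriented regular fibres $f_i$. For a torus $T$ between $N_i$ and $N_j$, let $f_{i,T},f_{j,T}\in H_1(T)$ be the two fibre classes. Put $n_T=f_{i,T}\cdot f_{j,T}\ne0$, where $T$ is oriented as part of $\partial N_i$. This number is unchanged when $i$ and $j$ are exchanged. The *charge* $e_i\in\mathbb Q$ is defined by
$$\sum_{T\subset\partial N_i}\frac{f_{j,T}}{n_T}=e_if_i\quad\text{in }H_1(N_i;\mathbb Q).\tag{1}$$
In such sums, $j$ denotes the piece across $T$. Following Neumann [N], form the symmetric matrix
$$A_{ii}=-|e_i|,\qquad A_{ij}=\sum_{T\subset N_i\cap N_j}\frac1{|n_T|}\quad(i\ne j),$$
and let $\lambda$ be its largest eigenvalue.

**Theorem B.** *Let $M$ be a graph manifold and $M'$ any good finite cover.*

1. *If $\lambda(M')>0$, then $M$ carries a metric without conjugate points.*
2. *If $M$ carries a metric without conjugate points, then either $\lambda(M')>0$, or $\lambda(M')=0$ and all charges of $M'$ have the same sign.*

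Call $M$ *exceptional* if some good cover has $\lambda=0$ and charges all of the same sign. An example is the mapping torus of a Dehn twist about an essential separating curve. **We do not decide the exceptional case.** All other closed 3-manifolds are decided, since a manifold without conjugate points is aspherical.

**Corollary C.** *Let $M$ be a closed aspherical 3-manifold that is not an exceptional graph manifold. Then $M$ carries a metric without conjugate points if and only if $M$ admits a flat metric or $\pi_1M$ contains the fundamental group of a closed hyperbolic surface.*

**Corollary D.** *For $i=1,2$, let $\Sigma_i$ be a compact orientable surface of positive genus with one boundary curve $h_i$. Glue the manifolds $\Sigma_i\times S^1$, with fibres $f_i$, by*
$$h_2=ah_1+cf_1,\qquad f_2=bh_1+df_1,\qquad ad-bc=\pm1,\quad bc\ne0.$$
*The result carries a metric without conjugate points if and only if $ad=0$.*

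Every matrix in $SL(2,\mathbb Z)$ with $|\mathrm{trace}|>2$ has $bc\ne0$. So Corollary D answers [IK, Question 8.2] for every gluing matrix, and both answers occur. The example of [O] has $a=b=c=1$ and $d=0$.

### Sources of the method

Theorem A is a short deduction from the Busemann function lemma of [IK]. The homomorphism comes from [CS, IK], and the inequality in (a) is recorded in [D]. The linear algebra in §3 follows [N, BS].

The main work is the proof of Theorem B(1). Its outline comes from [O]: join truncated cusped product pieces by convex collars and by torus necks with concave inverse metric, then estimate the index form on each passage through a neck. In the notation of §4, the neck of [O] is perturbative, with $\alpha=0$ and $|\beta|$ small. We need all $|\alpha|,|\beta|<1$. The new ingredient that gives this range is a convexity property of the height at which geodesics turn (Lemmas 4.2 and 4.3).

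## 2. Proof of Theorem A

Let $\Gamma$ act on the universal cover, so that $|\eta|=\min_qd(q,\eta q)$. Choose a unit-speed axis $c$ of $\gamma$, with $\gamma c(t)=c(t+|\gamma|)$, and put
$$b(q)=\lim_{t\to\infty}\big(d(q,c(t))-t\big).$$
We use [IK, Lemma 4.1 and Corollary 4.2]: for $\eta\in Z(\gamma)$, the number $\ell(\eta)=b(q)-b(\eta q)$ does not depend on $q$, and $\ell$ is a homomorphism with $\ell(\gamma)=|\gamma|$.

Since $b$ is 1-Lipschitz, $|\ell(\eta)|\le|\eta|$. Hence, with $o=c(0)$,
$$\ell(\eta)\le|\gamma^m\eta|-m|\gamma|\le d\big(\eta^{-1}o,c(m|\gamma|)\big)-m|\gamma|.$$
The right side tends to $b(\eta^{-1}o)=\ell(\eta)$. Thus $\ell_\gamma=\ell$.

Any homomorphism $\ell'$ with the two stated properties satisfies $\ell'(\eta)\le|\gamma^m\eta|-m|\gamma|$. So $\ell'\le\ell_\gamma$, and replacing $\eta$ by $\eta^{-1}$ gives equality. This proves (a).

In (b), the restriction of $\pm\ell_\gamma$ to $\langle\gamma,\eta\rangle$ has the two properties that characterize $\ell_\eta$. It therefore equals $\ell_\eta$ there.

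In (c), apply $\ell_{\gamma_i}$ to the $i$-th relation. The positive vector $\mathbf a=(|\gamma_i|)$ then satisfies $\mathbf a\le B\mathbf a$ componentwise. So $\mathbf a\le B^m\mathbf a$ for all $m$, and $B^m$ does not tend to zero. ∎

## 3. The obstruction for graph manifolds

On a good graph manifold, a *system* is a family of classes $\ell_i\in H^1(N_i;\mathbb R)$ with $a_i:=\ell_i(f_i)>0$. Put $c_{i,T}=\ell_i(f_{j,T})/a_j$. By (1),
$$e_ia_i=\sum_{T\subset\partial N_i}\frac{c_{i,T}\,a_j}{n_T}.\tag{2}$$

Conversely, any numbers $a_i>0$ and $c_{i,T}$ satisfying (2) come from a system. Indeed, $f_i\ne0$ in $H_1(N_i;\mathbb Q)$, and the quotient by $f_i$ is the rational homology of the underlying surface of the base. The classes $f_{j,T}/n_T$ project to its coherently oriented boundary curves. So (1) is, up to scale, the only linear relation among $f_i$ and the $f_{j,T}$.

Call a system *strict* if all $|c_{i,T}|<1$.

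**Lemma 3.1.** *If $\lambda>0$, there is a strict system.*

*Proof.* The matrix $A$ is irreducible and has nonnegative off-diagonal entries. By Perron–Frobenius, $\lambda$ has a positive eigenvector $(a_i)$. Since $\lambda>0$,
$$S_i:=\sum_{T\subset\partial N_i}\frac{a_j}{|n_T|}>|e_i|a_i.$$
Take $c_{i,T}=\operatorname{sgn}(n_T)\,e_ia_i/S_i$. ∎

**Proof of Theorem B(2).** Lift the metric to $M'$. The fibre $f_i$ is central in $\pi_1N_i$, so we may restrict $\ell_{f_i}$ to $\pi_1N_i$. By the formula in Theorem A(a), the resulting class $\ell_i$ does not depend on base paths. We obtain a system with $a_i=|f_i|$ and $|c_{i,T}|\le1$. By Theorem A(b), $c_{i,T}=c_{j,T}$ whenever either is $\pm1$.

Equation (2) gives $A\mathbf a\ge0$ componentwise, where $\mathbf a=(a_i)$. If some component is positive, then $\mathbf a^{\mathsf T}A\mathbf a>0$, so $\lambda>0$.

Otherwise $A\mathbf a=0$, and $\lambda=0$ by Perron–Frobenius. Each $e_i$ is then nonzero, and (2) forces $c_{i,T}=\operatorname{sgn}(e_in_T)$ for all $T\subset\partial N_i$. Since $c_{i,T}=c_{j,T}$, adjacent pieces have charges of the same sign. ∎

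## 4. Necks

Let $V$ be a real plane with basis $E_0,E_1$, and let $\alpha,\beta\in(-1,1)$. For $p\in V^*$ put
$$x=p(E_0),\qquad y=p(E_1),\qquad u=y-\alpha x,\qquad v=x-\beta y.$$
Let $(z_0,\theta_0)$ be the coordinates on $V$ dual to $(E_0,E_1-\alpha E_0)$, and let $(z_1,\theta_1)$ be dual to $(E_1,E_0-\beta E_1)$. Thus
$$p=x\,dz_0+u\,d\theta_0=y\,dz_1+v\,d\theta_1.$$

A path $H(r)=H(r,\cdot)$ of positive definite quadratic forms on $V^*$, for $r$ in an interval $J$, defines the metric $dr^2+H(r)^{-1}$ on $V\times J$. A dot denotes $\partial/\partial r$, and a prime denotes differentiation along a geodesic.

Along a unit-speed geodesic $\sigma$, the momentum $p=\langle\sigma',\cdot\rangle|_V$ is constant. The $V$-component of $\sigma'$ is $\frac12\partial H/\partial p$, and
$$(r')^2=1-H(r,p),\qquad r''=-\tfrac12\dot H(r,p).\tag{3}$$
Call $\sigma$ *generic* if $\max_rH(r,p)\ne1$. Write
$$I(\xi)=\int\big(|\xi'|^2-\langle R\xi,\xi\rangle\big)\,dt,\qquad R\xi=R(\xi,\sigma')\sigma'.$$

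**Proposition 4.1.** *For every sufficiently large $K$, there is a compact interval $J$, symmetric about $1/2$, and a smooth metric of this form on $V\times J$ with the following properties.*

*(N1) For some $c>0$, the metric near the left and right ends is, respectively,*
$$dr^2+c^2e^{-2Kr}d\theta_0^2+dz_0^2,\qquad dr^2+c^2e^{-2K(1-r)}d\theta_1^2+dz_1^2.$$

*(N2) There are functions $\varphi,\psi$ with*
$$H(r)=\varphi(r)x^2+\psi(r)u^2+\varphi(1-r)y^2+\psi(1-r)v^2.$$

*(N3) Every generic maximal geodesic of the interior either stays where the sectional curvature is nonpositive, or has finite length and satisfies $I(\xi)\ge0$ for every smooth field $\xi$ along its closure. No boundary condition is imposed on $\xi$.*

*The lower bound on $K$ depends only on $\alpha,\beta$. The data $J,c,\varphi,\psi$ depend only on $\alpha,\beta,K$.*

We first build a model neck, then analyse its geodesics, and finally modify its ends.

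### 4.1. The model

Put
$$H^0=x^2+\varepsilon u^2,\qquad H^1=y^2+\varepsilon v^2,\qquad Q=H^1-H^0.$$
The lines $u=0$ and $v=0$ are spanned by $(x,y)=(1,\alpha)$ and $(\beta,1)$. At these points $Q$ takes the values
$$\alpha^2-1+\varepsilon(1-\alpha\beta)^2\qquad\text{and}\qquad1-\beta^2-\varepsilon(1-\alpha\beta)^2.$$
Fix $\varepsilon\in(0,1)$ so that the first is negative and the second is positive. We can then fix $C\ge1$ so that
$$P_0=Cu^2-Q\qquad\text{and}\qquad P_1=Cv^2+Q$$
are positive definite. Put $\rho=\varepsilon/(4C)$.

Fix a smooth function $\tau:\mathbb R\to[0,1]$ that vanishes on $(-\infty,-1]$ and satisfies $\tau(t)+\tau(-t)=1$. Require its derivative $\tau'$ to be positive on $(-1,1)$ and nonincreasing on $[0,1]$. For $0<\delta<\rho/2$, define $H$ on $[-2\rho,1+2\rho]$ by
$$\dot H(r)=Cu^2-\tau\Big(\frac r\delta\Big)P_0-\tau\Big(\frac{r-1}\delta\Big)P_1,\qquad H(-2\rho)=x^2+\frac\varepsilon2u^2.$$
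Integration gives
$$H(r)=\begin{cases}x^2+(\varepsilon+Cr)u^2,&r\le-\delta,\\ H^0+rQ,&\delta\le r\le1-\delta,\\ y^2+(\varepsilon+C(1-r))v^2,&r\ge1+\delta.\end{cases}\tag{4}$$
We call $\{r<-\delta\}$ and $\{r>1+\delta\}$ the left and right *collars*. Each is the product of a surface and a line, the line having direction $E_0$ or $E_1$ respectively.

For every $p$, the function $H(\cdot,p)$ is concave. Its values at the two ends show that $H$ is positive definite, uniformly in $r$ and $\delta$. The forms $H$ and $\dot H$ are uniformly bounded. The construction is symmetric under $(r,x,u)\leftrightarrow(1-r,y,v)$, so $H$ has the form (N2).

Regard $H$ as a function of $(r,x,u)$. A subscript $u$ denotes differentiation at fixed $r,x$.

**Lemma 4.2.** *If $\delta$ is small enough, then at every point with $u\ge0$ and $\dot H>0$ we have $u>0$, $H_u>0$, and*
$$\mathcal D:=-\ddot HH_u^2+2\dot H\dot H_uH_u-\dot H^2H_{uu}\ge0.$$

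*Proof.* The concave function $H(\cdot,x,0)$ equals $x^2$ on the left collar. Hence $\dot H(r,x,0)\le0$ and $H(r,x,0)\le x^2$ for all $r$. In particular $u>0$ at our point.

By concavity, $H(\cdot,x,u)$ increases on $[-2\rho,r]$, so $H(r,x,u)>x^2$. Both $H$ and $\dot H$ are quadratic polynomials in $u$. Expanding their values at $u=0$ about our point gives
$$H_u>\tfrac12uH_{uu}>0,\qquad u\dot H_u\ge\dot H+\tfrac12u^2\dot H_{uu}.\tag{5}$$
If $\dot H_{uu}\ge0$, then (5) gives $2\dot H_uH_u\ge\dot HH_{uu}$. Since $\ddot H\le0$, we get $\mathcal D\ge0$.

Now suppose $\dot H_{uu}<0$. The number $q=\frac12Q_{uu}=1-\varepsilon(1-\beta^2)$ is positive. For $r\le1-\delta$, the form $\dot H$ is a convex combination of $Cu^2$ and $Q$. So we must have $r>1-\delta$. With $\tau$ evaluated at $t=(r-1)/\delta$,
$$\dot H=(1-\tau)Q-\tau Cv^2=(1-\tau)P_1-Cv^2.$$
From $\dot H>0$ we get $\tau<1$ and $Q(p)>0$. From $\dot H_{uu}<0$ we get $\tau>q/(q+C)$.

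In what follows, the $c_i$ are positive constants independent of $\delta$. On the set $q/(q+C)\le\tau<1$ we have $\tau'\ge c_1(1-\tau)$. This holds for $t\ge0$ because $\tau'$ is nonincreasing, and for $t\le0$ by compactness. Therefore
$$-\ddot H=\delta^{-1}\tau'P_1\ge c_1\delta^{-1}\dot H.$$

Fix a norm on $V^*$. Since $Q(p)>0$, we have $Cu^2>P_0(p)$, so (5) gives $H_u\ge c_2|p|$. Also $|2\dot H_uH_u-\dot HH_{uu}|\le c_3|p|^2$. Thus
$$\mathcal D\ge\dot H\,|p|^2\big(c_1c_2^2\delta^{-1}-c_3\big),$$
which is positive for small $\delta$. ∎

Fix $\delta$ so that the lemma and its mirror image both hold.

### 4.2. Geodesics of the model

**Lemma 4.3.** *Let $\sigma$ be a generic maximal geodesic in $V\times(-2\rho,1+2\rho)$. It has finite length, and either crosses monotonically from one end to the other, or turns once and leaves by the end it entered. Along $\sigma$ there is a symmetric solution of*
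$$U'+U^2+R=0$$
*such that $U\sigma'=0$ everywhere, $UE_0=0$ in the left collar, and $UE_1=0$ in the right collar.*

*Proof.* Suppose $F$ is a smooth local function with $|\nabla F|=1$ that has $\sigma$ as a gradient line. Then $U=\operatorname{Hess}F$ solves the equation and annihilates $\sigma'$. It also annihilates every parallel field $E$ for which $EF$ is constant. We construct such functions.

If $\max_rH(r,p)<1$, then $\sigma$ crosses monotonically by (3). Take $F=p\pm\int\sqrt{1-H(r,p)}\,dr$.

Suppose $\max_rH(r,p)>1$. Then $\sigma$ lies on one side of the interval $\{r:H(r,p)>1\}$. By symmetry assume it lies on the left, and let $r_*$ be the left endpoint of that interval. Concavity gives $\dot H>0$ on $[-2\rho,r_*]$. By (3), $\sigma$ turns exactly once, at height $r_*$, and has finite length. It does not meet the right collar, where $\dot H\le0$. Let the turn occur at $t=0$. Reversing $\sigma$ if necessary, we may assume $u>0$, by Lemma 4.2.

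Keep $x$ fixed and let $u$ vary near its given value. Let $Y(h,u)$ be the inverse of the increasing branch of $r\mapsto H(r,x,u)$. Implicit differentiation and Lemma 4.2 give
$$Y_u=-H_u/\dot H<0,\qquad Y_{uu}=\mathcal D/\dot H^3\ge0.\tag{6}$$
Let $\sigma_u$ be the unit-speed geodesic with momentum $(x,u)$ that turns at time $0$, at height $Y(1,u)$, over the same point of $V$ as $\sigma$. We claim that
$$\Phi(t,u,\zeta)=\sigma_u(t)+\zeta E_0$$
is a local diffeomorphism along $\sigma$. It suffices to show that $(t,u)\mapsto(r,\theta_0)$ has nonzero Jacobian.

At $t=0$, its partial derivatives are $(0,H_u/2)$ and $(Y_u,0)$, which are independent. For $t\ne0$ we have $r'\ne0$ and $\theta_0=\text{const}\pm\Theta(r,u)$, where
$$\Theta(r,u)=\int_r^{Y(1,u)}\frac{H_u}{2\sqrt{1-H}}\,d\tilde r=-\int_{H(r,x,u)}^1\frac{Y_u(h,u)}{2\sqrt{1-h}}\,dh.$$
The Jacobian is $\pm r'\Theta_u$. Since $Y$ is smooth up to $h=1$, we may differentiate the last integral. By (6),
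$$\Theta_u=-\frac{H_u^2}{2\dot H\sqrt{1-H}}-\int_{H(r,x,u)}^1\frac{Y_{uu}(h,u)}{2\sqrt{1-h}}\,dh<0.$$
This proves the claim.

All the $\sigma_u$ have unit speed, so $\langle\partial_t\Phi,\partial_u\Phi\rangle$ is independent of $t$. It vanishes at $t=0$. Also $\langle\partial_t\Phi,\partial_\zeta\Phi\rangle=x$. Hence the local functions $F=(t+x\zeta)\circ\Phi^{-1}$ have unit gradient $\partial_t\Phi$ and satisfy $E_0F=x$. Their Hessians define $U$ along all of $\sigma$. ∎

### 4.3. Proof of Proposition 4.1

On the left collar the model metric is
$$dr^2+w^2d\theta_0^2+dz_0^2,\qquad w=(\varepsilon+Cr)^{-1/2}.$$
The function $m_0=-\dot w/w$ is positive, decreasing, and at most $1/(4\rho)$. Moreover $\ddot w/w=3m_0^2\le\rho^{-2}$.

Let $K\ge24/\rho$ and $J=[-\rho-2/K,\,1+\rho+2/K]$. Choose a smooth nonincreasing function $m$ that equals $m_0$ on $[-\rho,-\delta]$ and equals $K$ for $r\le-\rho-1/K$. Redefine $w$ for $r\le-\rho$ by $-\dot w/w=m$, keeping $w(-\rho)$. Make the mirror change on the right.

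Properties (N1) and (N2) hold. The new collars have nonpositive curvature, because $\ddot w/w=m^2-\dot m>0$. In both the model and the new metric, $H(r,p)$ is nonincreasing as one moves outward in either collar. In particular, $\max_rH(r,p)$ is unchanged.

To prove (N3), let $\sigma$ be a generic maximal geodesic of the new metric. If it misses $\{-\rho/2<r<1+\rho/2\}$, it stays in a collar and we are done.

Otherwise, by Lemma 4.3 and (3), it consists of a compact *core* in $\{-\rho\le r\le1+\rho\}$ and two finite *tails* running monotonically out to the boundary. The core is part of a model geodesic. Let $U$ be the solution given by Lemma 4.3 along that model geodesic. The identity
$$|\xi'|^2-\langle R\xi,\xi\rangle=|\xi'-U\xi|^2+\langle U\xi,\xi\rangle'$$
shows that it suffices to prove, at each endpoint of the core,
$$I_{\rm tail}(\xi)\ge|\langle U\xi,\xi\rangle|.\tag{7}$$

By symmetry, consider an endpoint at $r=-\rho$. In the collar, $\sigma$ projects to a geodesic of the surface $dr^2+w^2d\theta_0^2$ with constant speed $s>0$. Let $\nu$ be its unit normal in the surface, and let $l$ be its arclength, with $l=0$ at the endpoint. Reversing time if necessary, assume $l\geq0$ on the tail. Put $h=\langle\xi,\nu\rangle$.

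*The right side of (7).* In the model collar, $U$ is symmetric and annihilates $\sigma'$ and $E_0$. So $U=sk\,\nu\otimes\nu$ for a function $k$ satisfying
$$\frac{dk}{dl}+k^2=3m_0^2\le\rho^{-2}.$$
The model geodesic stays in the model collar for $|l|\le\rho/2$, so $k$ is finite on this interval. Comparison with the solutions $\rho^{-1}\coth((l-l_*)/\rho)$ gives $|k(0)|\le\rho^{-1}\coth(1/2)<3/\rho$. Thus
$$|\langle U\xi,\xi\rangle|\le\frac{3s}{\rho}h(0)^2.\tag{8}$$

*The left side of (7).* In the new collar,
$$I_{\rm tail}(\xi)\ge s\mathcal E,\qquad\mathcal E=\int_{\rm tail}\Big(h_l^2+\frac{\ddot w}wh^2\Big)\,dl.$$
Since $\sigma$ reaches $r=-\rho/2$, Clairaut's relation gives, on the tail,
$$\Big(\frac{dr}{dl}\Big)^2\ge1-\frac{w(-\rho/2)^2}{w(-\rho)^2}=\frac17.$$
So the tail reaches $r=-\rho-1/K$ at some $l\le3/K$. It then runs for length at least $1/K$ in the region where $\ddot w/w=K^2$. Hence there is $l_1\le4/K$ with
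$$Kh(l_1)^2\le\int_{\rm tail}\frac{\ddot w}wh^2\,dl.$$
By Cauchy–Schwarz,
$$h(0)^2\le2h(l_1)^2+2l_1\int_0^{l_1}h_l^2\,dl\le\frac8K\mathcal E.$$
Therefore $I_{\rm tail}(\xi)\ge sKh(0)^2/8$. Together with (8) and $K\ge24/\rho$, this proves (7). ∎

## 5. Proof of Theorem B(1)

**An invariant system.** By Lemma 3.1, $M'$ has a strict system. Pulling back to a finite cover does not change the numbers $c_{i,T}$. So we may assume that $M'\to M$ is regular, with deck group $G$.

Let $G$ act on $\bigoplus_iH^1(N_i;\mathbb R)$ by pullback, multiplied on each piece by the sign with which it maps oriented fibres. This action preserves the set of strict systems. That set is convex, being defined by the inequalities $|\ell_i(f_{j,T})|<\ell_j(f_j)$. After averaging, we may assume that the system is $G$-invariant.

Fix $K$ large enough for Proposition 4.1 with each of the finitely many pairs $(\alpha,\beta)=(c_{i,T},c_{j,T})$. A small scale $\mu>0$ will be chosen afterwards.

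**The pieces.** The interior of a piece $N$ of $M$ is $(\mathbb H^2\times\mathbb R)/\Lambda$, where
$$g(q,z)=(\bar gq,\ \chi(g)z+t(g)),\qquad\chi(g)=\pm1.$$
The image $\bar\Lambda$ is a non-cocompact lattice in $\operatorname{Isom}\mathbb H^2$, and the kernel of $\Lambda\to\bar\Lambda$ is the fibre group. Scale $\mathbb H^2$ to have curvature $-K^2$.

Let $N_i$ be a piece of $M'$ above $N$. Then $\pi_1N_i$ is a normal subgroup of finite index in $\Lambda$, on which $\chi$ is trivial. Invariance of the system gives $\ell_i(ghg^{-1})=\chi(g)\ell_i(h)$. By transfer, $\ell_i$ extends to a cocycle $t':\Lambda\to\mathbb R$, that is, a function with $t'(gh)=t'(g)+\chi(g)t'(h)$.

Replace $t$ by $\mu t'$. The new action is smoothly conjugate to the old one. To see this, first rescale $z$ so that $t$ and $\mu t'$ agree on the fibre group. Their difference is then a cocycle of $\bar\Lambda$. Since $\bar\Lambda$ acts properly, a partition of unity gives a smooth function $\phi$ with
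$$\phi(\bar gq)=\chi(g)\phi(q)+(\mu t'-t)(g).$$
The map $(q,z)\mapsto(q,z+\phi(q))$ conjugates the two actions.

Thus the interior of $N$ has a nonpositively curved metric for which $dz$ represents $\mu\ell_i$ on $N_i$. In each cusp this metric lifts to
$$dr^2+e^{-2Kr}d\omega^2+dz^2.\tag{9}$$
The periods of $d\omega$ on a torus of $M'$ above the cusp form a nonzero homomorphism. It vanishes on the fibre and does not depend on $\mu$.

**The necks.** Let $S$ be a splitting surface of $M$. Choose a torus $T\subset M'$ above it, between $N_i$ and $N_j$. Apply Proposition 4.1 with
$$V=H_1(T;\mathbb R),\quad E_0=\frac{f_{i,T}}{\mu a_i},\quad E_1=\frac{f_{j,T}}{\mu a_j},\quad\alpha=c_{i,T},\quad\beta=c_{j,T}.$$
Then
$$z_0=\mu\ell_i|_V,\qquad\theta_0(f_{i,T})=0,\qquad\theta_0(f_{j,T})=\mu a_j,\tag{10}$$
and symmetrically at the other end.

A tubular neighbourhood of $S$ is $(V\times J)/\pi_1S$. Here $\pi_1S$ acts affinely on $V$, and the elements exchanging the two sides act on $J$ by $r\mapsto1-r$. The linear parts are given by the action of deck transformations on $H_1(T;\mathbb R)$.

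The vectors $E_1-\alpha E_0$ and $E_0-\beta E_1$ span the kernels of $\ell_i|_V$ and $\ell_j|_V$. By invariance of the system, a side-preserving element therefore fixes each of $x^2,u^2,y^2,v^2$. A side-exchanging element swaps $x^2\leftrightarrow y^2$ and $u^2\leftrightarrow v^2$. By (N2), the neck metric descends to the quotient.

**Gluing.** By (10), $\theta_0$ is a fixed nonzero multiple of $\mu\omega$ on $V$. So, for small $\mu$, the flat metric on $V$ at an end of the neck equals the cross-section metric of the corresponding cusp (9) at some depth. This depth tends to infinity as $\mu\to0$. Choose $\mu$ so small that all cusps can be truncated at these depths along disjoint embedded cross-sections.

By Bieberbach's theorem, each identification of boundary fundamental groups prescribed by $M$ is induced by an affine diffeomorphism, which is now an isometry. By (N1) and (9), the metrics glue smoothly. Homotopic diffeomorphisms of a torus or Klein bottle are isotopic, so the resulting manifold is diffeomorphic to $M$.

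**Absence of conjugate points.** A *passage* of a complete geodesic is a maximal open time interval spent in the interior of a neck. The set $\{p:\max_rH(r,p)=1\}$ meets each ray from the origin once, so it has measure zero in $V^*$. Hence almost every unit vector in a neck is tangent to a generic geodesic. Every passage contains a rational time, and the geodesic flow preserves Liouville measure. Consequently, for almost every unit tangent vector of $M$, all passages of its geodesic are generic.

Take such a geodesic and a smooth compactly supported field $\xi$ along it. Outside the passages, the integrand of $I(\xi)$ is nonnegative. Its integral over each passage is nonnegative by (N3). The integrand is integrable, so summing over the countably many passages gives $I(\xi)\ge0$.

If some geodesic had conjugate points, it would carry a smooth compactly supported field with $I(\xi)<0$. Using parallel frames, this inequality persists for all nearby initial vectors. That contradicts the preceding paragraph. ∎

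## 6. Consequences

### 6.1. Proof of Corollary C

We use geometrization.

For graph manifolds we use [N, Theorem 2.1]. It states that the fundamental group of a good graph manifold contains a closed hyperbolic surface group if and only if $\lambda>0$, or $\lambda=0$ and all charges have the same sign. Containing such a subgroup is invariant under finite covers. So the non-exceptional case follows from Theorem B.

Flat, hyperbolic and $\mathbb H^2\times\mathbb R$ manifolds have nonpositively curved metrics. So do non-geometric manifolds with a hyperbolic piece, by [L] and [KL1, Corollary 2.5]. Except in the flat case, these all contain closed hyperbolic surface groups. This is clear for $\mathbb H^2\times\mathbb R$, and is proved in [KM] for closed hyperbolic manifolds and in [CLR] for cusped hyperbolic pieces.

A Nil or $\widetilde{SL}_2$ manifold is finitely covered by an oriented circle bundle with nonzero Euler number. Its fibre is central and rationally null-homologous, so Theorem A(c) excludes a metric without conjugate points. A Sol manifold is finitely covered by a torus bundle with monodromy in $SL(2,\mathbb Z)$ of trace $m$, where $|m|>2$. For $\gamma\neq1$ in the torus group, $m[\gamma]=[t\gamma t^{-1}]+[t^{-1}\gamma t]$, where $t$ is the stable letter. Theorem A(c) with $B=(2/|m|)$ excludes this case too.

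None of these last three kinds of group contains a closed hyperbolic surface group. For Nil and Sol, the group is virtually solvable. For $\widetilde{SL}_2$, such a subgroup of the circle bundle group would meet the centre trivially. It would then inject into the base group with finite index, forcing the Euler number to vanish. ∎

### 6.2. Proof of Corollary D

Put $\Delta=ad-bc$. The curve $h_i$ is null-homologous in its piece. Hence $f_2=df_1$ in the homology of the first piece, and $f_1=\Delta af_2$ in that of the second. So $e_1=d/n_T$ and $e_2=\Delta a/n_T$, with $|n_T|=|b|$, and
$$A=\frac1{|b|}\begin{pmatrix}-|d|&1\\1&-|a|\end{pmatrix}.$$
Thus $\lambda>0$ exactly when $ad=0$. The second alternative in Theorem B(2) requires $\Delta ad=1$, that is, $bc=0$. ∎

More generally, for two Seifert pieces joined along one torus, put $D=n_T^2e_1e_2$. Theorem B gives a metric without conjugate points if $|D|<1$, and excludes one if $D\le-1$ or $D>1$. For $-1<D<0$, no finite cover contains an embedded $\pi_1$-injective closed surface of negative Euler characteristic [N, §2]. So such manifolds, too, can be free of conjugate points. Here (2) forces $\alpha\beta=D$, which is why necks with small parameters would not suffice.

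### 6.3. Theorem A(c) is strictly stronger than virtual splitting

Let $M_0$ be the manifold of Corollary D with $a=2$ and $b=c=d=1$. The relations of §6.2 give
$$B=\begin{pmatrix}0&1\\1/2&0\end{pmatrix},$$
whose spectral radius is less than $1$. So no closed manifold whose fundamental group contains $\pi_1M_0$ carries a metric without conjugate points. This applies to the aspherical manifold $M_0\times T^{n-3}$ for every $n\ge3$.

However, all centralizers in $\pi_1M_0$ virtually split. In the Bass–Serre tree, the common stabilizer of two distinct edges at a vertex is the fibre group of that vertex. Adjacent fibre groups meet trivially, so no nontrivial element fixes a path of three edges. The centralizer of a hyperbolic element therefore acts freely by translations on its axis, and is infinite cyclic. The centralizer of a nontrivial elliptic element $\gamma$ fixes a vertex of the bounded fixed tree of $\gamma$. It is thus the centralizer of $\gamma$ in a group $F\times\mathbb Z$ with $F$ free, and it virtually splits over $\gamma$. The property passes to products with $\mathbb Z^{n-3}$.

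The other restrictions recalled in §1 also hold. The same tree argument shows that solvable subgroups are virtually abelian. Abelian subgroups are undistorted because the vertex groups are [KL2].

### 6.4. Equality in Theorem A(a) can occur

The exceptional manifolds would be excluded if $|\ell_\gamma(\eta)|<|\eta|$ held whenever $\langle\gamma,\eta\rangle\cong\mathbb Z^2$. This is false.

**Proposition 6.1.** *For the metrics of §5, each torus group $\pi_1T$ contains independent elements $\gamma,\eta$ with $\ell_\gamma=\ell_\eta$ on $\pi_1T$. In particular, $\ell_\gamma(\eta)=|\eta|$.*

*Proof.* The binary form $Q$ is indefinite, hence nondegenerate. Choose $p_0$ with $Q(p_0)=0$ and $H^0(p_0)=1$. By (3) and (4), each $r\in[\delta,1-\delta]$ is the constant height of a unit-speed geodesic with velocity
$$\tfrac12\,\partial_p(H^0+rQ)(p_0).$$
These velocities fill a nondegenerate segment of the line $\{p_0=1\}\subset V$.

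Every $\gamma\in\pi_1T$ in the open cone over this segment is therefore represented by a closed geodesic of length $p_0(\gamma)$. Without conjugate points, closed geodesics minimize length in their free homotopy classes [IK, Lemma 2.1]. So $|\gamma|=p_0(\gamma)$ throughout the cone. The formula in Theorem A(a) now gives $\ell_\gamma=p_0$ on $\pi_1T$ for every such $\gamma$. ∎

Thus the stable norm of an abelian subgroup need not be strictly convex. This corrects the equality clause stated without proof alongside the Cauchy–Schwarz inequality in [D, §3]; the main theorems of [D] do not use that clause. It also answers the closing question of [D] negatively: for independent commuting elements $\gamma_i$, the matrix $(\ell_{\gamma_i}(\gamma_j))$ can be singular.
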